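\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Periodic stationary isothermic surfaces\\ for arbitrary initial temperatures\\ and some characterizations of the hyperplane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the heat flow in $\RR^N$ with an arbitrary bounded initial temperature. In every dimension we classify the flows having a stationary isothermic surface that is periodic in $N-1$ directions, such as an entire periodic graph. Either the surface is flat, or the initial temperature is a trigonometric polynomial in the directions spanned by its normals. The number $N-1$ is sharp. The proof rests on a finiteness theorem for sums of plane waves with a common level surface. This theorem also determines all hypersurfaces of flat tori on which eigenfunctions with unbounded eigenvalues vanish, a question of Bourgain and Rudnick. On compact analytic surfaces of negative curvature we show that such curves must be closed geodesics.
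\end{abstract}

\section{Introduction}

Let $N\ge2$ and $f\in L^\infty(\RR^N)$, and consider the bounded solution $u=u(x,t)$ of
\begin{equation}\label{heat}
\partial_tu=\Delta u\ \mbox{ in }\RR^N\times(0,+\infty),\qquad u=f\ \mbox{ on }\RR^N\times\{0\}.
\end{equation}
A set is called {\it stationary isothermic} if, for every $t>0$, the function $u(\cdot,t)$ takes a single value on it. We ask which hypersurfaces can be stationary isothermic, and for which $f$.

Most known answers concern temperatures that jump from $0$ to $1$ across the boundary of a domain. For the initial-boundary value problem, Magnanini and Sakaguchi characterized the sphere \cite{MS1} and, among entire graphs satisfying further conditions, the hyperplane \cite{MS2}; see also \cite{Sa}. For \eqref{heat} with $f$ a characteristic function, the classification problem was raised in \cite{MPS} and studied in $\RR^3$ in \cite{MPeS}. These works derive a curvature equation from the short-time behavior of $u$.

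For general $f$ no such equation exists, since every level surface of a bounded solution of $\Delta f+\lambda^2f=0$ is stationary isothermic. Compactly supported data were treated by Agranovsky and Quinto \cite{AQ} in the plane, and by Agranovsky \cite{Ag} for ruled surfaces in $\RR^3$. For periodic data the problem contains a question of Bourgain and Rudnick \cite{BR}: on which hypersurfaces of a flat torus can eigenfunctions with arbitrarily large eigenvalues vanish? They answered it on $\RR^2/\ZZ^2$. In higher dimensions they gave cylindrical examples and excluded hypersurfaces with nonzero Gauss--Kronecker curvature.

Here we allow every bounded $f$ and assume nothing about curvature. A {\it hypersurface} $\Gamma$ will mean a connected real analytic submanifold of codimension one, which may be a small piece. Let $V$ be the linear span of its normal vectors, put $W=V^\perp$, and write $x=x_V+x_W$. Thus $\Gamma$ is a piece of a cylinder parallel to $W$, and it lies in a hyperplane exactly when $\dim V=1$. A {\it trigonometric polynomial} is a finite sum $\sum c_\xi e^{i\xi\cdot x}$ with arbitrary real frequencies $\xi$. We call it a {\it wave} if all its frequencies have the same length.

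Our main theorem is the following classification.

\begin{theorem}\label{th:main}
Let $f\in L^\infty(\RR^N)$ be non-constant, let $\Gamma$ be a hypersurface, and let $L$ be the group generated by $N-1$ linearly independent vectors. Suppose that $\Gamma+L$ is stationary isothermic. Then one of the following holds.
\begin{itemize}
\item[\rm(a)] $\Gamma$ lies in a hyperplane, and $f$ is the sum of a function of $x_V$ and a function that is odd under the reflection in this hyperplane.
\item[\rm(b)] $\dim V\ge2$, and $f$ is a finite sum
\begin{equation}\label{form}
f(x)=\sum_{j=1}^m\phi_j(x_V)\,g_j(x_W),
\end{equation}
where the $\phi_j$ are waves on $V$ and $g_j\in L^\infty(W)$. For each $j$, either $\phi_j$ vanishes on $\Gamma$, or $\phi_j$ is constant on $\Gamma$ and $g_j\equiv1$. The frequencies of the $\phi_j$ belong to a finite set depending only on $\Gamma$.
\end{itemize}
Conversely, in both cases $\Gamma$ is stationary isothermic.
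\end{theorem}

\begin{corollary}\label{co:plane}
In Theorem {\rm\ref{th:main}}, each of the following conditions forces $\Gamma$ to lie in a hyperplane:
\begin{itemize}
\item[\rm(i)] $f$ takes at most countably many values, for instance $f$ is the characteristic function of a measurable set;
\item[\rm(ii)] the support of $f$ contains no two-dimensional affine plane;
\item[\rm(iii)] $N=2$ and $f$ is not a trigonometric polynomial.
\end{itemize}
\end{corollary}

\noindent{\bf Remark.} The hypothesis holds for every stationary isothermic entire periodic graph, whatever $f$ is. It also holds for every stationary isothermic hypersurface when $f$ is periodic in $N-1$ directions. Curved graphs do occur: $f=\sin x_N+\frac1{2N}\sum_{j<N}\cos x_j$ vanishes on one. The number $N-1$ cannot be lowered, because $\mathbb S^1\times\RR^{N-2}$ is stationary isothermic for every bounded function of $x_1^2+x_2^2$. Finally, analyticity of $\Gamma$ costs little. A stationary isothermic topological hypersurface lies in a proper real analytic set, so an open dense part of it is analytic.
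\medskip

The core of the proof is a statement in which periodicity plays no role.

\begin{theorem}\label{th:waves}
Let $\Gamma$ be a hypersurface that does not lie in a hyperplane. Then there is a finite set $\Xi\subset V$ such that $\xi_V\in\Xi$ for every frequency $\xi$ of every wave that is constant on $\Gamma$. In particular, if $W=\{0\}$, these waves span a finite-dimensional space.
\end{theorem}

It answers the question of \cite{BR} on all flat tori. For a lattice $\Lambda$ we write $\Lambda^*=\{\xi\in\operatorname{span}\Lambda:\xi\cdot\Lambda\subset2\pi\ZZ\}$.

\begin{corollary}\label{co:torus}
Let $\RR^N/\Lambda$ be a flat torus and $\Gamma\subset\RR^N$ a hypersurface. Eigenfunctions of the torus with arbitrarily large eigenvalues vanish on $\Gamma$ if and only if one of the following holds:
\begin{itemize}
\item[\rm(i)] $\Gamma$ lies in a hyperplane orthogonal to a nonzero vector of $\Lambda^*$;
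\item[\rm(ii)] some eigenfunction vanishes on $\Gamma$, and some nonzero vector of $\Lambda^*$ is everywhere tangent to $\Gamma$.
\end{itemize}
\end{corollary}

One step of the argument is local and allows variable coefficients. Together with a theorem of Dyatlov, Jin and Nonnenmacher \cite{DJN}, it characterizes geodesics in negatively curved conductors.

\begin{theorem}\label{th:negative}
Let $M$ be a closed connected real analytic Riemannian surface of negative curvature, and let $\Gamma\subset M$ be a real analytic arc that is not geodesic. Then there is $C>0$ such that
\begin{equation}\label{good}
\sup_{x,y\in\Gamma}|\phi(x)-\phi(y)|\ge e^{-C\lambda}\|\phi\|_{L^2(M)}
\end{equation}
whenever $\Delta\phi+\lambda^2\phi=0$ on $M$ and $\lambda\ge C$. Consequently, if the initial temperature $f\in L^2(M)$ is not a finite sum of eigenfunctions, every stationary isothermic analytic arc lies on a closed geodesic.
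\end{theorem}

Section \ref{s:waves} contains the proof of Theorem \ref{th:waves}. Theorems \ref{th:main} and \ref{th:negative} are proved in Sections \ref{s:main} and \ref{s:negative}. Section \ref{s:remarks} relates the results and methods to earlier ones.

\section{A proof of Theorem \ref{th:waves}}\label{s:waves}

By analyticity, the normals of any open piece of $\Gamma$ span $V$. So we may shrink $\Gamma$ whenever convenient. A small piece is a product of a hypersurface $\Gamma_0\subset V$ and a ball of $W$, and a wave that is constant on it is constant on $\Gamma_0\times W$. Group its terms according to $\xi_W$. Each group is $e^{i\xi_W\cdot x}$ times a wave on $V$ that is constant on $\Gamma_0$, and this constant is zero if $\xi_W\ne0$. Hence we may assume that
\[
V=\RR^N,\qquad N\ge2.
\]
Let $I$ be the ideal of trigonometric polynomials vanishing on $\Gamma$. If $I=\{0\}$, there is nothing to prove, so we assume $I\neq\{0\}$. Four lemmas are needed.

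\begin{lemma}\label{le:generator}
The ideal $I$ is generated by one real-valued trigonometric polynomial $P$, and $\nabla P\not\equiv0$ on $\Gamma$.
\end{lemma}

\begin{proof}
We use two classical theorems. Ax's theorem \cite{Ax} states that, if analytic functions $y_1,\dots,y_n$ on a connected manifold are linearly independent over $\mathbb Q$ modulo constants, then
\[
\operatorname{trdeg}_{\CC}\CC(y_1,\dots,y_n,e^{y_1},\dots,e^{y_n})\ge n+\operatorname{rank}(dy_1,\dots,dy_n).
\]
The theorem of Ritt and Gourin \cite{Ri,Go} states that, if a complex polynomial $P$ is irreducible and has at least three terms, then the number of irreducible factors of $P(z_1^q,\dots,z_n^q)$ is bounded independently of $q\in\mathbb N$.

Let $G\subset\RR^N$ be a finitely generated group that spans $\RR^N$, with $\ZZ$-basis $\alpha_1,\dots,\alpha_n$. The trigonometric polynomials with frequencies in $G$ form the ring $\mathcal R_G$ of Laurent polynomials in $z_j=e^{i\alpha_j\cdot x}$. The ideal $I\cap\mathcal R_G$ is prime, since $\Gamma$ is connected and analytic.

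As $\Gamma$ lies in no hyperplane, Ax's theorem applies to $y_j=i\alpha_j\cdot x|_\Gamma$. These functions have rank $N-1$ and generate a field of transcendence degree at most $N$. Hence the $z_j|_\Gamma$ generate a field of transcendence degree at least $n-1$. So $I\cap\mathcal R_G$ has height at most one, and any irreducible element in it generates it.

Fix $G$ for which this ideal is nonzero, and let $P$ be a generator. It has at least three terms, because the zeros of a binomial lie on a discrete family of parallel hyperplanes. Choose $q$ maximizing the number of irreducible factors of $P(z_1^q,\dots,z_n^q)$. Replace $G$ by $q^{-1}G$, and $P$ by a factor that belongs to $I$. Now $P$ is irreducible in $\mathcal R_{G'}$ for every finitely generated group of the form $G'=p^{-1}G\oplus G''$ with $p\in\mathbb N$. Every finite set of frequencies lies in such a group. Thus $P$ generates $I$.

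The conjugate $\overline P$ also generates $I$, so $\overline P=ce^{i\xi\cdot x}P$ with $|c|=1$. Then $\sqrt c\,e^{i\xi\cdot x/2}P$ is a real generator. If all the $\partial_jP$ were in $I$, they would be multiples of $P$. By induction all derivatives of $P$ would vanish on $\Gamma$, which is impossible.
\end{proof}

Shrink $\Gamma$ so that $\nabla P\ne0$ on it. From now on $G$ is the group generated by the frequencies of $P$, and $\alpha_1,\dots,\alpha_n$ is a $\ZZ$-basis of $G$. Let $\TT=(\RR/2\pi\ZZ)^n$ with its probability Haar measure, and let $\|\cdot\|$ be the norm of $L^2(\TT)$. Define
\[
\pi k=\sum_jk_j\alpha_j\quad(k\in\RR^n),\qquad \iota x=(\alpha_1\cdot x,\dots,\alpha_n\cdot x)\quad(x\in\RR^N).
\]
Then $k\cdot\iota x=\pi k\cdot x$. The map $\pi$ is injective on $\ZZ^n$, and so $\iota(\RR^N)$ is dense in $\TT$.

Call a finite set $E\subset\ZZ^n$ {\it spherical} if $\pi E$ lies on a sphere. Its {\it dimension} is that of the affine hull of $\pi E$. If this dimension is positive, exactly one sphere in the affine hull contains $\pi E$, and we denote its center by $c(E)$. Given $R\ge1$, join $k,l\in E$ when $|k-l|\le R$. The connected components are the {\it $R$-clusters} of $E$.

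\begin{lemma}\label{le:cluster}
For each $R$ there is a finite set $\Xi_R\subset\RR^N$ with the following property. If $E$ is spherical of dimension $j\ge1$ and $k$ belongs to an $R$-cluster of $E$ of dimension $j$, then $\pi k-c(E)\in\Xi_R$.
\end{lemma}

\begin{proof}
If $k\in E'\subset E$ and $E'$ has the same dimension as $E$, then
\begin{equation}\label{center}
\pi k-c(E)=-c(E'-k).
\end{equation}
We claim that connected spherical sets of dimension at most $j$ have at most $B_j$ points, for some $B_j$. We can take $B_0=1$. Let $E$ be connected and spherical, of dimension $j$, with more than $B_{j-1}$ points. Each $k\in E$ lies in a connected subset $E_k$ with exactly $B_{j-1}+1$ points, and $E_k$ must have dimension $j$. There are only finitely many possibilities for $E_k-k$. By \eqref{center} and the injectivity of $\pi$, different points $k$ give different sets $E_k-k$. This proves the claim.

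Hence there are only finitely many clusters up to translation, and \eqref{center} gives the lemma.
\end{proof}

For the standard torus, the next inequality is due to Connes \cite{Co}.

\begin{lemma}\label{le:connes}
For each non-empty open set $U\subset\TT$ there is $c_U>0$ such that
\[
\int_U|\Phi|^2\,dy\ge c_U\|\Phi\|^2
\]
for all $\Phi(y)=\sum_{k\in E}c_ke^{ik\cdot y}$ with $E$ spherical.
\end{lemma}

\begin{proof}
We use induction on the dimension $j$ of $E$, for all $U$ at once. The case $j=0$ is trivial. Let $j\ge1$, and take a nonzero continuous function $0\le\chi\le1$ supported in $U$. By the inductive hypothesis there is $c>0$ such that $\int\chi|\Phi|^2\ge2c\|\Phi\|^2$ in dimensions less than $j$. Choose a real trigonometric polynomial $p$ on $\TT$ with $\chi-c\le p\le\chi$, and choose $R$ so that its frequencies satisfy $|k|\le R$.

Let $E$ have dimension $j$. Split $\Phi=\sum_a\Phi_a$ according to the $R$-clusters, and let $\Phi'$ be the sum over the clusters of dimension $j$. Then
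\[
\int_U|\Phi|^2\ge\int_\TT p|\Phi|^2=\sum_a\int_\TT p|\Phi_a|^2\ge c\|\Phi-\Phi'\|^2-c\|\Phi'\|^2 .
\]
Suppose that $\|\Phi\|=1$ and $\int_U|\Phi|^2\to0$ along a sequence. Then eventually $\|\Phi'\|^2\ge1/3$. Multiplying $\Phi$ by a character, we may assume that $0$ belongs to a cluster of dimension $j$. By Lemma \ref{le:cluster}, the sets $\pi E$ then lie in a fixed ball, and the frequencies of $\Phi'$ lie in a fixed finite set.

So a subsequence converges weakly to some $\Phi_\infty\neq0$. This limit vanishes on $U$, and $\pi k$ is bounded on its spectrum. Let $\Psi$ be the convolution of $\Phi_\infty$ with a mollifier of small support, so that $\Psi$ vanishes near some point $y_0$. The function $x\mapsto\Psi(y_0+\iota x)$ is real analytic and vanishes near $0$, hence everywhere. By density $\Psi=0$. Thus $\Phi_\infty=0$, a contradiction.
\end{proof}

The fourth lemma is a maximum principle in the complex domain. We state it with variable coefficients for use in Section \ref{s:negative}. Let $B\subset\CC^N$ be an open ball, and let $\Delta=\sum g^{jk}\partial_j\partial_k+\sum b^j\partial_j$ have holomorphic coefficients near $\overline B$, where $\partial_j=\partial/\partial z_j$ and $g^{jk}=g^{kj}$. Put $\langle p,q\rangle=\sum g^{jk}p_jq_k$. For a smooth real function $\psi$ put $D\psi=2\partial\psi$, so that
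\[
\psi(z+w)=\psi(z)+\re(D\psi(z)\cdot w)+O(|w|^2).
\]

\begin{lemma}\label{le:complex}
Let $\rho>0$ be smooth near $\overline B$, with $\langle D\rho,D\rho\rangle=-1$. Let $F$ be holomorphic near $\overline B$, and suppose that
\begin{equation}\label{transversal}
F(z_0)=0,\qquad\langle D\rho,\partial F\rangle(z_0)\ne0
\end{equation}
at some $z_0\in B$. Then there are $r_1,\eta,\lambda_0>0$ such that every holomorphic solution of $\Delta\phi+\lambda^2\phi=0$ in $B$ with $\lambda\ge\lambda_0$ satisfies
\begin{equation}\label{gain}
\sup_{|z-z_0|\le r_1}|\phi|e^{-\lambda\rho}\le e^{-\eta\lambda}\Big(\sup_B|\phi|e^{-\lambda\rho}+\sup_{B\cap\{F=0\}}|\phi|\Big).
\end{equation}
The same constants serve for all sufficiently small perturbations of $z_0$ and $F$ that keep $F(z_0)=0$.
\end{lemma}

\begin{proof}
Take $z_0=0$. We first perturb the weight $\rho$. For small $z$ and $\delta$, the implicit function theorem and \eqref{transversal} give a unique small $\alpha=\alpha(z,\delta)\in\CC$ such that
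\[
\langle\zeta,\zeta\rangle=-1,\qquad\mbox{where }\ \zeta=D\rho+2\delta\bar z+\alpha\,\partial F .
\]
The function $\alpha$ is smooth and vanishes when $z=0$ or $\delta=0$. Hence $|\alpha|\le C\delta|z|$ and $|d_z\alpha|\le C\delta$ for $\delta>0$. Set
\[
\psi=\rho+|F|^2+\delta|z|^2+\re(\alpha F).
\]
Then $D\psi=\zeta+2\overline F\partial F+O(\delta|F|)$, and so
\[
\langle D\psi,D\psi\rangle+1=4\overline F\langle D\rho,\partial F\rangle+O(\delta|F|+|F|^2).
\]
Therefore we can fix $r,\delta,c>0$ such that, for $|z|\le r$,
\begin{equation}\label{weight}
|\langle D\psi,D\psi\rangle+1|\ge c|F|,\qquad\psi\ge\rho+\tfrac\delta2|z|^2 .
\end{equation}

Normalize the bracket in \eqref{gain} to be $1$, and fix $\eta>0$ with $2\eta<\min\{\delta r^2/8,\ \min_{\overline B}\rho\}$. Let $m$ be the maximum of $|\phi|e^{-\lambda\psi}$ on $\{|z|\le r\}$. Since $\psi(0)=\rho(0)$, it suffices to prove that $m\le e^{-2\eta\lambda}$ for large $\lambda$.

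Suppose that $m>e^{-2\eta\lambda}$. By \eqref{weight}, the maximum is attained at a point $z_*$ with $|z_*|<r/2$. The holomorphic function
\[
H(w)=\frac{\phi(z_*+\lambda^{-1/2}w)}{\phi(z_*)}\exp\big(-\lambda^{1/2}D\psi(z_*)\cdot w\big),\qquad|w|\le1,
\]
satisfies $H(0)=1$ and $|H(w)|\le e^{C|w|^2}$. Hence $\partial H(0)=0$, and by Cauchy's estimates the first and second derivatives of $H$ are bounded for $|w|\le1/2$. The equation for $\phi$ at $z_*$ thus reads
\[
\lambda^2\big(\langle D\psi,D\psi\rangle(z_*)+1\big)=O(\lambda).
\]
By \eqref{weight}, $F(z_*)=O(\lambda^{-1})$. Since $\partial F\ne0$, there is a zero $z'$ of $F$ with $|z'-z_*|=O(\lambda^{-1})$. It corresponds to $w=O(\lambda^{-1/2})$, so
\[
|\phi(z')|e^{-\lambda\psi(z')}=m\,(1+O(\lambda^{-1/2})).
\]
But the left-hand side is at most $e^{-\lambda\min\rho}$. This is a contradiction for large $\lambda$.

All constants depend only on $\rho$, on $\Delta$, on an upper bound for $F$, and on lower bounds for $|\langle D\rho,\partial F\rangle(z_0)|$ and $\operatorname{dist}(z_0,\partial B)$. This gives the last assertion.
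\end{proof}

Points satisfying \eqref{transversal} come from lines that just miss $\Gamma$. Let $F$ be a real analytic defining function of $\Gamma$. Since $\Gamma$ is not flat, after changing the sign of $F$ if necessary there is a tangent line $\gamma_0$, with unit speed, such that $F(\gamma_0(t))=\kappa t^2+O(t^3)$ and $\kappa>0$. Embed it in a smooth family of unit speed lines $\gamma_\varepsilon$ with $F(\gamma_\varepsilon(0))=\varepsilon$. Then
\begin{equation}\label{miss}
\varepsilon^{-1}F(\gamma_\varepsilon(\sqrt\varepsilon\,s))\to1+\kappa s^2\quad\mbox{ as }\varepsilon\downarrow0,
\end{equation}
locally uniformly for $s\in\CC$. So for small $\varepsilon>0$ the function $F\circ\gamma_\varepsilon$ has a simple zero $t_0$ near $0$ with $\im t_0>0$. For $\rho(z)=|\im z|$ we have $D\rho=-i\im z/|\im z|$. Thus $\langle D\rho,D\rho\rangle=-1$ off $\RR^N$, and $D\rho=-i\dot\gamma_\varepsilon$ at $z_0=\gamma_\varepsilon(t_0)$. Since the zero is simple, \eqref{transversal} holds.

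\medskip\noindent{\it Proof of Theorem \ref{th:waves}.}
Write $P(x)=\mathbf P(\iota x)$, where $\mathbf P$ is a real trigonometric polynomial on $\TT$. The set
\[
Z=\{y\in\TT:\mathbf P(y)=0,\ \pi\nabla\mathbf P(y)\ne0\}
\]
is a smooth submanifold of codimension one containing $\iota\Gamma$. On $Z$ put $\nu=\pi\nabla\mathbf P/|\pi\nabla\mathbf P|$. For $x\in\Gamma$, the vector $\nu(\iota x)$ is a unit normal to $\Gamma$ at $x$.

If a wave $\phi$ equals $b$ on $\Gamma$, then $P$ divides $\phi-b$. So $P$ also divides the part of $\phi-b$ whose frequencies lie in any one coset of $G$. It is therefore enough to consider waves $e^{i\theta\cdot x}\Phi(\iota x)$ such that
\begin{equation}\label{admissible}
\begin{gathered}
\Phi(y)=\sum_kc_ke^{ik\cdot y},\qquad\theta+\pi k=\lambda\omega_k,\quad|\omega_k|=1,\quad\lambda>0,\\
\mathbf P\mbox{ divides }\Phi-b,\qquad\mbox{and either }b=0\mbox{ or }\theta=0 .
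\end{gathered}
\end{equation}

We first prove that $\lambda$ is bounded. Otherwise there is a sequence of such waves with $\|\Phi\|=1$ and $\lambda\to\infty$; we omit its index. We may assume that the probability measures $\sum|c_k|^2\delta_{\omega_k}$ converge weakly to a measure $\mu$ on $\mathbb S^{N-1}$. Put $\Theta=\supp\mu\neq\emptyset$. Steps 1--3 give a contradiction.

\medskip\noindent{\it Step 1: $\Theta\ne\mathbb S^{N-1}$.}
Use \eqref{miss} with $F=P$ to obtain a point $z_0=x_0-i\tau\omega$, where $\tau>0$ and $|\omega|=1$. Let $B$ be a small ball centered at $z_0$. For $y\in\TT$ define the entire functions
\[
\phi^y(z)=e^{i\theta\cdot z}\Phi(y+\iota z),\qquad F^y(z)=\mathbf P(y+\iota z).
\]
Then $\Delta\phi^y+\lambda^2\phi^y=0$, and $\phi^y=b$ on the complex zero set of $F^y$.

If $b\ne0$, then $\theta=0$. Integrating from $Z$ along a transversal direction $\iota v$ gives $|b|\le C(\|\Phi\|+\|\partial_{\iota v}\Phi\|)\le C\lambda$. Next, Parseval's identity gives
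\begin{equation}\label{parseval}
\int_\TT|\phi^y(z)|^2dy=\sum_k|c_k|^2e^{-2\lambda\omega_k\cdot\im z}\le e^{2\lambda|\im z|}.
\end{equation}
By the mean value inequality on balls of radius $1/\lambda$, it follows that
\[
\int_\TT\sup_B\big(|\phi^y|^2e^{-2\lambda|\im z|}\big)\,dy\le C\lambda^{2N}.
\]

For $y$ in a fixed neighborhood $U$ of $0$, the function $F^y$ has a zero close to $z_0$, and Lemma \ref{le:complex} applies uniformly. Hence
\[
\int_U|\phi^y(z_0)|^2dy\le C\lambda^{2N}e^{2\lambda(\tau-\eta)}.
\]
The function $y\mapsto\phi^y(z_0)$ has a spherical set of frequencies. By Lemma \ref{le:connes} and \eqref{parseval},
\[
\sum_k|c_k|^2e^{2\lambda\tau\,\omega_k\cdot\omega}\le C\lambda^{2N}e^{2\lambda(\tau-\eta)}.
\]
So $\mu$ vanishes on the cap $\{e:e\cdot\omega>1-\eta/(2\tau)\}$, and $\omega\notin\Theta$.

\medskip\noindent{\it Step 2: $\Theta$ is invariant under $\sigma_{\nu(\iota x)}$ for every $x\in\Gamma$.}
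Here $\sigma_e$ denotes the reflection in $e^\perp$. Suppose that $\omega\in\Theta$ and $\omega^*=\sigma_{\nu_0}\omega\notin\Theta$, where $\nu_0=\nu(\iota x)$. Then $\omega\cdot\nu_0\ne0$. The normal of $\Gamma$ is nowhere locally constant, so after moving $x$ slightly we also have $\omega\ne\pm\nu_0$.

Choose a closed cap $A^*$ centered at $\omega^*$, disjoint from $\Theta$ and from $\sigma_{\nu_0}A^*$. Then choose a closed cap $A$ centered at $\omega$ and a symmetric open neighborhood $\mathcal N$ of $\pm\nu_0$ in $\mathbb S^{N-1}$, both so small that
\[
A\cap(A^*\cup\mathcal N)=\emptyset,\qquad\sigma_eA\subset A^*,\quad\sigma_eA^*\cap A^*=\emptyset\quad\mbox{for }e\in\mathcal N .
\]
Take $0\le\chi\in C_c^\infty(Z)$, equal to $1$ near $\iota x$, with $\nu\in\mathcal N$ on its support. Put
\begin{equation}\label{kernel}
K(k)=\int_Z\chi\,e^{ik\cdot y}\,dS .
\end{equation}
The open cone $\mathcal C=\{k\in\RR^n:\pi k\ne0,\ \pi k/|\pi k|\in\mathcal N\}$ contains the normals of $Z$ on $\supp\chi$. Integration by parts on $Z$ therefore gives $|K(k)|\le C_s(1+|k|)^{-s}$ for $k\notin\mathcal C$ and every $s$.

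If $k-l\in\mathcal C$, then $\omega_k=\sigma_e\omega_l$ with $e=\pi(k-l)/|\pi(k-l)|\in\mathcal N$. Consequently
\begin{equation}\label{decay}
|K(k-l)|\le C_s(1+|k-l|)^{-s}\quad\mbox{if }\ \omega_l\in A,\ \omega_k\notin A^*,\ \mbox{ or if }\ \omega_k,\omega_l\in A^*.
\end{equation}
By Schur's test, $\int_Z\chi|\Psi|^2\le C\|\Psi\|^2$ for every sum $\Psi=\sum d_ke^{ik\cdot y}$ whose directions $\omega_k$ all lie in $A$, or all lie in $A^*$.

Let $0\le\beta\le1$ be smooth on $\mathbb S^{N-1}$, with $\beta(\omega)=1$ and support in $A\cap\{|e-\omega|\le\delta\}$. The small number $\delta$ will be fixed below. Write $\Phi_\beta=\sum\beta(\omega_k)c_ke^{ik\cdot y}$, and let $\Phi^*$ be the part of $\Phi$ with $\omega_k\in A^*$. We make three observations.

First, $\|\Phi^*\|\to0$ because $A^*$ is closed and $\mu(A^*)=0$. Hence $\int_Z\chi\Phi^*\overline{\Phi_{\beta^2}}\to0$.

Second,
\[
\int_Z\chi\Phi\overline{\Phi_{\beta^2}}=b\sum_l\beta(\omega_l)^2\,\bar c_l\,K(-l)\to0 .
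\]
Indeed, if $b\neq0$ then $\theta=0$, so the indices in this sum satisfy $-l\notin\mathcal C$ and $|l|\ge c\lambda$, while $|b|\le C\lambda$.

Third, the difference $\int_Z\chi(\Phi-\Phi^*)\overline{\Phi_{\beta^2}}-\int_Z\chi|\Phi_\beta|^2$ equals
\[
\sum_{\omega_k\notin A^*,\ \omega_l\in A}K(k-l)\,c_k\bar c_l\,\beta(\omega_l)\big(\beta(\omega_l)-\beta(\omega_k)\big).
\]
This is $O(\lambda^{-1})$ by \eqref{decay} and Schur's test, since $|\omega_k-\omega_l|\le C|k-l|/\lambda$.

The three observations show that
\begin{equation}\label{trace}
\int_Z\chi|\Phi_\beta|^2\,dS\to0 .
\end{equation}

We contradict this by computing a flux. Consider the $\RR^N$-valued function
\[
J=\re\Big(\overline{\Phi_\beta}\sum_k\omega_k\,\beta(\omega_k)\,c_ke^{ik\cdot y}\Big).
\]
The vector field $\iota J$ on $\TT$ has zero divergence, since $(\omega_k-\omega_l)\cdot(\omega_k+\omega_l)=0$. By \eqref{trace} and the Cauchy--Schwarz inequality,
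\[
\int_Z\chi|J|\,dS\to0,\qquad\int_\TT\big|J-\omega|\Phi_\beta|^2\big|\,dy\le\delta\|\Phi_\beta\|^2 .
\]
As $\omega\cdot\nu_0\ne0$, the vector $\iota\omega$ is transversal to $Z$ at $\iota x$. So $(p,s)$ are coordinates on
\[
Q=\{p+s\,\iota\omega:\ p\in Z_0,\ 0<s<\varepsilon\}
\]
for a small $\varepsilon>0$ and a small neighborhood $Z_0\subset\{\chi=1\}$ of $\iota x$. Take a nonzero $0\le\zeta_0\in C_c^\infty(Z_0)$ and put $\zeta=(\varepsilon-s)\zeta_0(p)$. The divergence theorem gives $\int_Q\nabla\zeta\cdot\iota J\to0$. On the other hand, $\nabla\zeta\cdot\iota\omega=-\zeta_0$, and Lemma \ref{le:connes} gives
\[
-\int_Q\nabla\zeta\cdot\iota J\ge\int_Q\zeta_0|\Phi_\beta|^2-C\delta\|\Phi_\beta\|^2\ge(c-C\delta)\|\Phi_\beta\|^2 ,
\]
where $c,C>0$ do not depend on $\delta$. Fix $\delta<c/C$. Since $\|\Phi_\beta\|^2\to\int\beta^2d\mu>0$, we have a contradiction.

\medskip\noindent{\it Step 3: $\Theta=\mathbb S^{N-1}$.}
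Let $\mathfrak g$ be the Lie algebra of the closed group of orthogonal maps preserving $\Theta$. Take a curve in $\Gamma$ along which the normal $\nu(s)$ satisfies $\nu'(0)\ne0$. Differentiating $\sigma_{\nu(s)}\sigma_{\nu(0)}$ at $s=0$ shows that $\mathfrak{so}(X_0)\subset\mathfrak g$, where $X_0=\operatorname{span}\{\nu(0),\nu'(0)\}$. Let $X\supset X_0$ be a maximal subspace with $\mathfrak{so}(X)\subset\mathfrak g$.

Suppose that $X\ne\RR^N$. Then some normal $e$ close to $\nu(0)$ lies neither in $X$ nor in $X^\perp$. So $\sigma_eX$ is a hyperplane of $X_1=X+\RR e$ different from $X$. The algebra $\mathfrak{so}(\sigma_eX)$ is contained in $\mathfrak g\cap\mathfrak{so}(X_1)$ but not in $\mathfrak{so}(X)$. As $\mathfrak{so}(X_1)/\mathfrak{so}(X)\cong X$ is an irreducible real $\mathfrak{so}(X)$-module, we get $\mathfrak{so}(X_1)\subset\mathfrak g$, against maximality. Hence $\Theta$ is invariant under $SO(N)$.

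Steps 1 and 3 are incompatible. Thus $\lambda\le\lambda_*$ in \eqref{admissible}, for some $\lambda_*$ depending only on $\Gamma$.

\medskip\noindent{\it Step 4: only finitely many frequencies occur.}
Since $V=\RR^N$, we can choose $0\le\chi\in C_c^\infty(Z)$ with $\int_Z\chi=1$ such that the values of $\nu$ on $\{\chi>0\}$ span $\RR^N$. Define $K$ by \eqref{kernel} with this $\chi$.

For each unit vector $v$, the direction $\iota v$ is transversal to $Z$ at some point of $\{\chi>0\}$. Short segments issuing from $Z$ near that point then cover an open set, which can be kept fixed when $v$ varies slightly. If the frequency set of $\Psi$ is spherical of dimension less than $N$, then $|\Psi|$ is constant along $\iota v$ for some $v$. So Lemma \ref{le:connes} and the compactness of $\mathbb S^{N-1}$ give $c>0$ such that all these $\Psi$ satisfy
\begin{equation}\label{lowdim}
\int_Z\chi|\Psi|^2\,dS\ge c\|\Psi\|^2 .
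\end{equation}

On $\supp\chi$ the normals of $Z$ stay away from $\ker\pi$. Hence $K$ decays rapidly on $\{k\in\ZZ^n:|\pi k|\le2\lambda_*\}$. Choose $R$ so large that
\[
\varepsilon=\sum_{|k|>R,\ |\pi k|\le2\lambda_*}|K(k)|\quad\mbox{ satisfies }\quad\varepsilon+\varepsilon^2<c,
\]
and put $\Xi_0=\Xi_R\cup\{\pi k:k\in\ZZ^n,\ |k|\le R\}$.

Suppose that a wave as in \eqref{admissible} has no frequency $\theta+\pi k$ in $\Xi_0$. By Lemma \ref{le:cluster}, all its $R$-clusters have dimension less than $N$. By \eqref{lowdim} and Schur's test,
\[
|b|^2=\int_Z\chi|\Phi|^2\,dS\ge(c-\varepsilon)\|\Phi\|^2 .
\]
But either $b=0$, or $\theta=0$ and $|b|=|\sum c_kK(k)|\le\varepsilon\|\Phi\|$. Hence $\Phi=0$.

Thus each nonzero wave as in \eqref{admissible} has a frequency in the finite set $\Xi_0$. This leaves finitely many possibilities for $\lambda$ and for the coset $\theta+G$. For each of them the waves form a vector space, and a wave in this space is determined by its coefficients on $\Xi_0$. So the space is finite-dimensional, and only finitely many frequencies occur. \qed

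\begin{proof}[Proof of Corollary \ref{co:torus}]
Suppose that eigenfunctions with unbounded eigenvalues vanish on $\Gamma$. If $\Gamma$ lies in a hyperplane, they vanish on the whole hyperplane. Its image is then not dense in the torus, and (i) follows. Otherwise Theorem \ref{th:waves} gives infinitely many $\xi\in\Lambda^*$ with $\xi_V\in\Xi$. Two of them have the same projection to $V$, and their difference lies in $W$. This is (ii).

Conversely, let $\xi$ be the vector in (i) or (ii). In case (i) use $\sin(j\xi\cdot(x-x_0))$ with $x_0\in\Gamma$ and $j\in\mathbb N$. In case (ii), group the terms of the given eigenfunction according to the $W$-component of the frequency. Each group vanishes on $\Gamma$, and its product with $e^{ij\xi\cdot x}$ is again an eigenfunction.
\end{proof}

\section{A proof of Theorem \ref{th:main}}\label{s:main}

Let $a(t)$ be the value of $u(\cdot,t)$ on $\Gamma+L$. The vectors of $W$ are everywhere tangent to $\Gamma$, and $u(\cdot,t)$ is analytic. Hence
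\begin{equation}\label{extended}
u(\cdot,t)=a(t)\quad\mbox{ on }\ \Gamma+L+W.
\end{equation}
We use two standard facts. The heat semigroup is injective on tempered distributions. By Bernstein's inequality, a bounded function whose Fourier transform is supported in a subspace is constant in the directions orthogonal to that subspace.

Suppose first that $\dim V=1$, and translate so that $\Gamma\subset W$. Let $f_e(s,w)$, with $s\in V$ and $w\in W$, be the part of $f$ that is even in $s$. By \eqref{extended} and the injectivity of the heat semigroup on $W$,
\[
(4\pi t)^{-1/2}\int_Ve^{-s^2/4t}f_e(s,w)\,ds=a(t)
\]
for almost every $w$ and all rational $t>0$. By the uniqueness theorem for the Laplace transform, $f_e$ does not depend on $w$. This is (a).

Now let $\dim V\ge2$. Choose coordinates $\xi=(\xi',\xi_N)$ in which $L$ is a lattice of $\RR^{N-1}=\{x_N=0\}$. Define
\[
\Pi:\RR^N\to Y=(\RR^{N-1}/L^*)\times\RR\times W,\qquad\Pi(\xi)=(\xi'\bmod L^*,\ |\xi|^2,\ \xi_W).
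\]
This map is proper and has finite fibers. We claim that
\begin{equation}\label{push}
\mbox{the distribution }\ \Pi_*(e^{i\xi\cdot x}\hat f)\ \mbox{ on $Y$ does not depend on }x\in\Gamma.
\end{equation}
Indeed, by \eqref{extended} and the uniqueness theorem for the Laplace transform, $f$ has the same spherical means about all points of $\Gamma+L+W$. So for $m\in C_c^\infty(\RR)$, $\ell\in L$, $\tau\in\RR$ and $w\in W$, the number
\[
\big\langle\hat f,\ e^{i\xi\cdot x}\,m(|\xi|^2)\,e^{i(\xi\cdot\ell+\tau|\xi|^2+\xi\cdot w)}\big\rangle
\]
does not depend on $x\in\Gamma$. These numbers form the Fourier transform on $Y$ of the compactly supported distribution $\Pi_*(e^{i\xi\cdot x}m(|\xi|^2)\hat f)$. This proves \eqref{push}.

Let $\Xi$ be given by Theorem \ref{th:waves}. The union of the fibers of $\Pi$ that meet $\Xi+W$ is $\Xi^*+W$, where
\[
\Xi^*=\{\zeta+k:\ \zeta\in\Xi,\ k\in V,\ k'\in L^*,\ |\zeta+k|=|\zeta|\}
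\]
is a finite set. We next show that
\begin{equation}\label{spectrum}
\supp\hat f\subset\Xi^*+W .
\end{equation}

Suppose not. Then $S=\Pi(\supp\hat f)\setminus\Pi(\Xi+W)$ is a non-empty, relatively open subset of $\Pi(\supp\hat f)$. The map $\Pi$ may fail to be an immersion where $\xi_N=0$, so we select a point of $S$ with care. For $p=(\theta,s,w)\in Y$, let $n(p)$ be the number of $\xi'\in\theta+L^*$ with $|\xi'|^2=s$. Choose $p_0\in S$ minimizing $n$. Let $\xi^1,\dots,\xi^J$ be the points of its fiber, with $\xi^1\in\supp\hat f$.

Fix a local representative of $\theta$. For $p$ near $p_0$, every $k\in L^*$ with $|\theta+k|^2=s$ satisfies the same equation at $p_0$. By minimality, the two sets of solutions $k$ coincide when $p\in S$. Consequently,
\begin{equation}\label{grazing}
\mbox{if $\xi^j_N=0$, then }\ \supp\hat f\subset\{\xi_N=0\}\ \mbox{ near }\xi^j .
\end{equation}

Let $\chi_j$ be a smooth cutoff with small support, equal to $1$ near $\xi^j$, and put $T_j=\Pi_*(\chi_j\hat f)$. For $p$ near $p_0$, let $\theta_j$ be the representative of $\theta$ close to $(\xi^j)'$, and define the smooth maps
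\[
\varsigma_j(p)=\begin{cases}\big(\theta_j,\ \operatorname{sgn}(\xi_N^j)\sqrt{s-|\theta_j|^2}\,\big)&\mbox{if }\xi_N^j\ne0,\\ (\theta_j,\ 0)&\mbox{if }\xi_N^j=0.\end{cases}
\]
Then $(\varsigma_j)_*T_j=\chi_j\hat f$. In the first case this holds because $\varsigma_j\circ\Pi$ is the identity near $\xi^j$. In the second case, $\chi_j\hat f$ is the Fourier transform of a bounded function. By \eqref{grazing} this function is independent of $x_N$, so $\chi_j\hat f$ acts on test functions only through their restrictions to $\{\xi_N=0\}$.

It follows that $\Pi_*(e^{i\xi\cdot x}\hat f)=\sum_je^{i\varsigma_j\cdot x}T_j$ near $p_0$. Fix $x_0\in\Gamma$. By \eqref{push},
\begin{equation}\label{system}
\sum_{j=1}^J\big(e^{i\varsigma_j(p)\cdot x}-e^{i\varsigma_j(p)\cdot x_0}\big)T_j=0\quad\mbox{ near $p_0$, for every }x\in\Gamma.
\end{equation}
The vectors $\xi^j=\varsigma_j(p_0)$ have equal lengths, and $\xi_V^j\notin\Xi$. By Theorem \ref{th:waves}, the functions $e^{i\xi^j\cdot x}-e^{i\xi^j\cdot x_0}$ are linearly independent on $\Gamma$. So for $J$ suitable points $x$, the system \eqref{system} has a smooth matrix that is invertible near $p_0$. Hence all the $T_j$ vanish near $p_0$, and $\hat f$ vanishes near $\xi^1$. This contradiction proves \eqref{spectrum}.

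Applying smooth Fourier multipliers in $\xi_V$, we deduce from \eqref{spectrum} that
\[
f(x)=\sum_{\zeta\in\Xi^*}e^{i\zeta\cdot x_V}h_\zeta(x_W),\qquad h_\zeta\in L^\infty(W).
\]
By \eqref{extended} and the injectivity of the heat semigroup on $W$, for each $x\in\Gamma$ and $t>0$ we have
\[
\sum_\zeta e^{-|\zeta|^2t}e^{i\zeta\cdot x}h_\zeta(w)=a(t)\quad\mbox{ for almost every }w\in W.
\]
The functions $e^{-\lambda^2t}$ are linearly independent. So for each $\lambda$ there is a constant $b_\lambda$ such that, for almost every $w$, the wave $\sum_{|\zeta|=\lambda}h_\zeta(w)e^{i\zeta\cdot x}$ equals $b_\lambda$ on $\Gamma$. The waves with these frequencies and this property form a finite-dimensional affine space. Choosing a point in it and a basis of its direction space gives \eqref{form}. The frequencies of the $\phi_j$ lie in $\Xi$ by Theorem \ref{th:waves}. This is (b).

The converse follows by separation of variables, since the heat flow preserves oddness and multiplies a wave by a function of $t$. \qed

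\begin{proof}[Proof of Corollary \ref{co:plane}]
Suppose that (b) holds. Then $f(\cdot,x_W)$ is real analytic on $V$ for almost every $x_W$.

Under (i), this function is constant on a set of positive measure, hence constant. So $u$ does not depend on $x_V$, and \eqref{extended} makes $f$ constant. Under (ii), it vanishes on a non-empty open subset of $V$, so $f=0$. Under (iii), we have $W=\{0\}$, so $f$ is a trigonometric polynomial. Each conclusion contradicts the hypotheses.
\end{proof}

\section{A proof of Theorem \ref{th:negative}}\label{s:negative}

We rely on two known results.

\medskip\noindent{\bf(A)} (Grauert tubes; see \cite{Bo,GS,Ze}.) There is $\tau_0>0$ such that $(x,v)\mapsto\exp_x(iv)$ maps $\{|v|<\tau_0\}\subset TM$ diffeomorphically onto a neighborhood of $M$ in its complexification. Put $\rho(\exp_x(iv))=|v|$. Every unit speed geodesic $\gamma$ extends holomorphically to $\{|\im t|<\tau_0\}$, and $\rho(\gamma(t))=|\im t|$. For $\im t>0$, the covector $D\rho(\gamma(t))$ is dual to $-i\dot\gamma(t)$ under the complexified metric. In particular, $\langle D\rho,D\rho\rangle=-1$ off $M$. Eigenfunctions extend holomorphically to this neighborhood, and for each $0<\tau<\tau_0$,
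\[
\sup_{\rho\le\tau}|\phi|\le C_\tau(1+\lambda)^{C_\tau}e^{\tau\lambda}\|\phi\|_{L^2(M)} .
\]

\noindent{\bf(B)} (\cite{DJN}; \cite{DJ} in constant curvature.) Let $a\in C_c^\infty(T^*M)$ be not identically zero on the unit cosphere bundle. Then $\|\phi\|_{L^2}\le C_a\|\mathrm{Op}_h(a)\phi\|_{L^2}$ for all eigenfunctions with $h=1/\lambda$ sufficiently small.
\medskip

Suppose that \eqref{good} fails for every $C$. Then there are normalized eigenfunctions $\phi_n$ with $\lambda_n\ge n$ whose oscillation on $\Gamma$ is at most $e^{-n\lambda_n}$. By (A),
\begin{equation}\label{growth}
|\phi_n|\le e^{\lambda_n(\rho+o(1))}
\end{equation}
uniformly on compact subsets of the tube.

Take analytic coordinates centered at a point of $\Gamma$ with nonzero geodesic curvature, in which $\Gamma=\{x_2=0\}$. Put $F=z_2$. The function $\phi_n(z_1,0)-\phi_n(0)$ is bounded by $e^{C\lambda_n}$ on a fixed disc, and by $e^{-n\lambda_n}$ on its real diameter. By the two-constants theorem, it tends to $0$ uniformly on a smaller disc. Thus $|\phi_n|\le e^{o(\lambda_n)}$ on $\{F=0\}$ near the origin.

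The construction \eqref{miss} applies with geodesics in place of lines. In view of (A), it gives a point
\[
z_0=\exp_{x_0}(i\tau v_0),\qquad\tau>0,\quad|v_0|=1,
\]
that is as close to the origin as we wish and satisfies \eqref{transversal}. By Lemma \ref{le:complex} and \eqref{growth}, there is $\eta>0$ such that
\begin{equation}\label{small}
|\phi_n|\le e^{\lambda_n(\rho-\eta)}\quad\mbox{ near $z_0$, for large }n.
\end{equation}

We transfer this gain toward the real domain. For unit vectors $(x,v)$ close to $(x_0,v_0)$, the function
\[
t\mapsto\lambda_n^{-1}\log|\phi_n(\exp_x(tv))|-\im t
\]
is subharmonic on a rectangle $\{|\re t|\le1,\ 0\le\im t\le\tau_1\}$, where $\tau<\tau_1<\tau_0$. It is at most $o(1)$ there by \eqref{growth}. By \eqref{small}, it is at most $-\eta$ on a fixed disc centered at $i\tau$. By Hopf's lemma, the harmonic measure of this disc at the point $is$ is at least $cs$ for small $s\ge0$. Hence there is $\kappa>0$ such that
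\[
|\phi_n(\exp_x(isv))|\le e^{\lambda_n((1-3\kappa)s+o(1))}
\]
uniformly for these $(x,v)$ and small $s\ge0$.

Now use analytic coordinates centered at $x_0$ with $g_{jk}(0)=\delta_{jk}$. Since $\exp_x(iw)=x+iw+O(|w|^2)$, there is $0<r<\kappa$ such that
\begin{equation}\label{wedge}
|\phi_n(x+isv_0)|\le e^{\lambda_n((1-2\kappa)s+o(1))}\quad\mbox{ for }|x|\le r,\ 0\le s\le r .
\end{equation}
Consider the FBI transform
\[
T_n(y,\xi)=\int_{|x|<r}e^{-i\lambda_n\xi\cdot x-\lambda_n(x-y)^2/2}\,\phi_n(x)\,dx .
\]
Deform the domain of integration to $x+is(x)v_0$, where $s\in C_c^\infty(\{|x|<r\})$, $0\le s\le r$ and $s(0)>0$. By \eqref{wedge}, the new integrand is bounded by a constant times
\[
\exp\lambda_n\Big(s\,\xi\cdot v_0-\tfrac12|x-y|^2+\tfrac12s^2+(1-2\kappa)s+o(1)\Big).
\]
At $(y,\xi)=(0,-v_0)$ the bracket is at most $-\frac12|x|^2-\kappa s(x)+o(1)$, which is negative uniformly in $x$ for large $n$. So $T_n$ decays exponentially, uniformly near $(0,-v_0)$.

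By the FBI characterization of the semiclassical wave front set \cite[Chapter 3]{Ma}, we have $\|\mathrm{Op}_{1/\lambda_n}(a)\phi_n\|_{L^2}\to0$ for every $a$ supported close to the unit covector $(0,-v_0)$. This contradicts (B), and \eqref{good} is proved.

Finally, write the heat flow as $u=\sum e^{-\lambda^2t}f_\lambda$, where $f_\lambda$ is the projection of $f$ to an eigenspace. If an arc is stationary isothermic, the uniqueness theorem for Dirichlet series shows that each $f_\lambda$ is constant on it. If infinitely many $f_\lambda$ are nonzero, \eqref{good} forces the arc to be geodesic. By analyticity, the complete geodesic then lies in a level set of a non-constant eigenfunction. This compact analytic set has finite length. A non-closed geodesic meets itself only transversally, so its image has infinite length. Hence the geodesic is closed. \qed

\section{Concluding remarks}\label{s:remarks}

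Corollary \ref{co:torus} contains the non-persistence theorems of \cite{BR}, since nonzero Gauss--Kronecker curvature implies $W=\{0\}$. Three ideas in Section \ref{s:waves} come from that paper: restricting to the complexified hypersurface, grouping frequencies into clusters, and reflecting in tangent hyperplanes. The curvature assumption is removed by Lemma \ref{le:complex}, which needs only one curved direction, and by Steps 2 and 3. That lemma is an elementary relative of the uniqueness theorems of analytic microlocal analysis \cite{Sj}. Lemmas \ref{le:generator}--\ref{le:connes} remove the lattice. This is what lets us treat entire periodic graphs, whose vertical frequencies lie in no lattice.

Lower bounds like \eqref{good} were obtained by Jung \cite{Ju} for horocycles and geodesic circles on hyperbolic surfaces, by El-Hajj and Toth \cite{ET} for convex curves and quantum ergodic sequences in planar domains, and by Toth and Zelditch \cite{TZ} for subsequences of density one. Theorem \ref{th:negative} covers every non-geodesic analytic arc and all sufficiently high eigenfunctions. By \cite{TZ}, it follows that a real eigenfunction of large eigenvalue $\lambda^2$ has $O(\lambda)$ zeros on each compact subarc.

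For characteristic functions, Theorem \ref{th:main} settles the problem of \cite{MPS} for surfaces periodic in $N-1$ directions, with no regularity of the set. The surface lies in a hyperplane, say $\{x_N=0\}$. By (a), for almost every $s$ the slices of the set at heights $s$ and $-s$ are both empty, both full, or complementary, up to null sets. The surface is allowed to lie in the boundary of the set. The helicoid of \cite{MPS}, which is periodic in only $N-2$ directions, shows that the hypothesis is sharp in that case too.

Our results do not contain those of \cite{MS2,Sa}, where the data are special but the graph need not be periodic. Nor do they decide the conjecture of \cite{AQ} on compactly supported data for $N\ge3$, or the question of \cite{BR} on the round sphere. In those settings solutions may concentrate along a few rays, and we have no substitute for Lemma \ref{le:connes} or for (B).

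\end{document}
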